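\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{Th}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Le}{Lemma}

\begin{document}
\title[Decomposable solutions of differential equations]{Decomposable polynomial solutions of linear differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the complex polynomials $f$ which satisfy a linear differential equation of bounded order with coefficients of bounded degree. This class contains the terms of any linear recurrence sequence of polynomials, the polynomials with boundedly many terms, and the hypergeometric polynomials. We show that if $f=g\circ h$, then $g$ and $h$ again belong to the class, with bounds independent of $\deg f$, and we determine which pairs $(g,h)$ occur. The main step is to prove that the class is integrally closed, which extends the theorem of Fuchs, Mantova and Zannier on fewnomials.
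\end{abstract}
\maketitle

\section{Introduction and Results}

Write $D=d/dx$. Suppose that $f\in\C(x)$ satisfies a differential equation
\begin{equation}\label{ode}
Lf=0,\qquad L=a_r(x)D^r+\cdots+a_1(x)D+a_0(x),\quad a_r\neq0,
\end{equation}
where $r\le\ell$ and the $a_i\in\C[x]$ have degree at most $\ell$. We call the least possible $\ell$ the \emph{complexity} of $f$ and denote it by $\cx(f)$. The coefficients of the $a_i$ are arbitrary, so a bound on $\cx(f)$ gives no bound on $\deg f$. By linear algebra (cf.\ \cite{St80}), the complexity of a sum or product is bounded in terms of the complexities of its two members, and $\cx(g\circ h)$ is bounded in terms of $\cx(g)$ and $\deg h$.

Many familiar families have bounded complexity. A polynomial with $\ell$ terms is annihilated by an operator $(xD-n_1)\cdots(xD-n_\ell)$. If $(G_n)_{n=0}^\infty$ is a sequence of polynomials whose generating function $\sum G_n(x)z^n$ is holonomic in the two variables, then elimination (see \cite{Ze90}) gives a nonzero operator $L\in\C[n,x][D]$ with
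\begin{equation}\label{seq}
L(n)G_n=0,\qquad n\in\N,
\end{equation}
so that $\cx(G_n)$ is bounded. This covers the classical orthogonal polynomials, the hypergeometric polynomials ${}_pF_q(-n,\ldots;x)$, and the Taylor polynomials of a holonomic power series. It also covers every sequence satisfying a recurrence
\begin{equation}\label{rec}
G_{n+d}=A_{d-1}G_{n+d-1}+\cdots+A_0G_n,\qquad A_0,\ldots,A_{d-1}\in\C[x],
\end{equation}
since then the generating function is rational.

A polynomial of degree $>1$ is \emph{decomposable} if it equals $g\circ h$ with $\deg g,\deg h>1$, and \emph{indecomposable} otherwise. The theory of decompositions goes back to Ritt \cite{R22}. By the criterion of Bilu and Tichy \cite{BT00} it governs the integral solutions of equations $f_1(x)=f_2(y)$, and the families above have been examined one at a time with this in view. Fuchs, Karolus and Kreso \cite{FKK} treated minimal, simple, non-degenerate recurrences \eqref{rec} with $d=2$. They bounded $\deg g$ independently of $n$ when $G_n=g\circ h$, where $h$ is indecomposable and is not a power or a Chebyshev polynomial up to linear changes, provided that a certain unit equation has no vanishing subsum. A version for $d=3$, with a similar proviso, is given in \cite{DR}. Fuchs and Karolus \cite{FK} expressed the expectation that such a bound holds in general and without the proviso. They also described $h$ when $\deg g$ is fixed and $G_n$ is a sum of powers of polynomials with a dominant root; see \cite{FH} for Diophantine results on such sums. For the classical orthogonal polynomials see Stoll and Tichy \cite{ST03}.

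Here we describe the decompositions of all polynomials of bounded complexity. For linear $\lambda\in\C[x]$, the pairs $(g,h)$ and $(g\circ\lambda^{-1},\lambda\circ h)$ are called \emph{equivalent}. The Chebyshev polynomials are normalized by $T_n(u+1/u)=u^n+u^{-n}$.

There are four simple ways to produce a composite of bounded complexity. The first two are to let one of $g$, $h$ have bounded degree and the other bounded complexity. For the third, let $h$ have few distinct roots. Then $h'/h$ has bounded degree and $y=h^n$ solves
\begin{equation}\label{pow}
y'-n(h'/h)y=0,
\end{equation}
so we may take for $g$ any polynomial with few terms. For the fourth, let $h^2-4$ have few roots of odd multiplicity, that is, let $h$ come from a polynomial Pell equation of bounded degree. Then $v=h'^2/(h^2-4)$ has bounded degree and $y=T_n(h)$ solves
\begin{equation}\label{cheb}
y''-\frac{v'}{2v}\,y'-n^2vy=0,
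\end{equation}
so we may take for $g$ any short linear combination of Chebyshev polynomials.

Our main result says that there are no other ways.

\begin{Th}\label{thm1}
For every $\ell\ge2$ there is a constant $B(\ell)$ with the following property. Let $g,h\in\C[x]$ be non-constant with $\cx(g\circ h)\le\ell$. Then
\begin{equation}\label{both}
\cx(g)\le\ell,\qquad \cx(h)\le B(\ell),
\end{equation}
and, after passing to an equivalent pair, one of the following holds:
\begin{enumerate}
\item[i)] $\deg h\le3\ell^2$,
\item[ii)] $\deg g\le\ell^4$,
\item[iii)] $h$ has at most $\ell$ distinct roots and $g$ has at most $\ell^4$ terms,
\item[iv)] $h^2-4$ has at most $\ell$ distinct roots of odd multiplicity and $g$ is a linear combination of at most $\ell^4$ Chebyshev polynomials.
\end{enumerate}
Conversely, if \eqref{both} and one of \textup{i)--iv)} hold, then $\cx(g\circ h)$ is bounded in terms of $\ell$.
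\end{Th}

The theorem applies to \eqref{rec} with $\ell$ independent of $n$, for every order $d$ and with no assumption on subsums or characteristic roots. The list i)--iv) may be seen as a polynomial counterpart of Steinmetz's theorem \cite{S80} that transcendental meromorphic solutions of \eqref{ode} are pseudo-prime. The difficult part of Theorem~\ref{thm1} is the bound for $\cx(h)$, even when $g(x)=x^2$. We obtain it from a statement about arbitrary monic equations.

\begin{Th}\label{thm2}
For all $d,\ell\ge1$ there is a constant $B(d,\ell)$ with the following property. If $f_1,\ldots,f_d\in\C(x)$ have complexity at most $\ell$ and $h\in\C(x)$ satisfies
\[
h^d+f_1h^{d-1}+\cdots+f_d=0,
\]
then $\cx(h)\le B(d,\ell)$.
\end{Th}

The model for these results is the theory of polynomials with few terms. Schinzel \cite{S87} proved the conjecture of Erd\H os and R\'enyi that $h$ has boundedly many terms if $h^2$ does. Zannier bounded $\deg g$ in terms of the number of terms of $g\circ h$, unless $h=ax^m+b$ \cite{Z07}, and then bounded the number of terms of $h$ \cite{Z08}. Fuchs, Mantova and Zannier \cite{FMZ} proved the analogue of Theorem~\ref{thm2} for the number of terms. They point out that subtle difficulties seem to arise already when the monomials are replaced by the functions $x^m(1-x)^n$. These have complexity at most $2$, so Theorem~\ref{thm2} applies to them.

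The theorem of \cite{FMZ} is a consequence of ours. Indeed, if the $f_i$ are polynomials with at most $\ell$ terms, then $\cx(h(x^M))\le B(d,\ell)$ for every $M$. For large $M$ the pair $(h,x^M)$ can only be of type ii) or iii), so $h$ has boundedly many terms. The same reasoning shows that $(x^{M^2}-1)/(x^M-1)$ has unbounded complexity, so the equation in Theorem~\ref{thm2} must be monic. Unlike the proof in \cite{FMZ}, ours gives no explicit value of $B(d,\ell)$, and hence none of $B(\ell)$.

For a sequence \eqref{seq}, the two theorems give an indecomposability criterion in terms of the single operator $L$. We say that $L$ is a \emph{pullback} by a polynomial $h$ if, when $L$ is made monic as an operator in $h'^{-1}D$, its coefficients are rational functions of $h$. Let $\Omega$ be an algebraic closure of $\C(n)$.

\begin{Th}\label{thm3}
Let the nonzero polynomials $G_n$ satisfy \eqref{seq}, where $L$ has order $r\ge2$. Assume that the differential Galois group of $L$ over $\Omega(x)$ contains $\mathrm{SL}_r$ or $\mathrm{Sp}_r$, and that $L$ is not a pullback by any $h\in\Omega[x]$ of degree at least $2$. Then $G_n$ is indecomposable for all large $n$. If moreover all $G_n$ lie in $\Q[x]$, then for all large $m,n$ with $\deg G_m\ne\deg G_n$ the equation $G_m(x)=G_n(y)$ has only finitely many integer solutions.
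\end{Th}

Let us outline the proof of Theorem~\ref{thm2}. We work in an ultrapower of $\C(x)$, a point of view proposed for fewnomials by Fornasiero (see \cite{FMZ}). The $f_i$ describe a curve in a homogeneous space under their differential Galois group, and $h$ lifts this curve to a finite cover. We must show that the cover is unramified. The curve almost never meets a subvariety of codimension two, and hence almost never meets the ramification divisor. This use of a gcd estimate follows Corvaja and Zannier \cite{CZ08}, who dealt with covers of a two-dimensional torus. We then move the curve by the group and show that a ramification divisor cannot be avoided. These arguments need all heights to have the same order of magnitude. To pass from one order of magnitude to the next, we show that $h$ satisfies a differential equation of smaller height whose additional singularities are only apparent.

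Section~\ref{sec2} contains the differential Galois theory that we need, and Section~\ref{sec3} contains two lemmas on algebraic functions and on Fuchsian equations. We prove Theorem~\ref{thm2} in Section~\ref{sec4}, Theorem~\ref{thm1} in Section~\ref{sec5}, and Theorem~\ref{thm3} in Section~\ref{sec6}.

\section{Linear differential equations via Galois theory}\label{sec2}

Let $(k,D)$ be a differential field of characteristic zero with algebraically closed field of constants $\CC$. An element of a differential extension is \emph{holonomic over $k$} if its derivatives span a finite-dimensional $k$-vector space. Let $P$ be the Picard--Vessiot ring of a linear differential equation over $k$, let $Q$ be its field of fractions, and let $G=\Gal(Q/k)$, with identity component $G^0$. The following facts are standard; see \cite[Chapters 1 and 2]{PS} and \cite[Chapter VI]{Ko}.

\begin{Pro}\label{pv}
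\begin{enumerate}
\item The ring $P$ is a smooth $k$-algebra with no $D$-stable ideals other than $0$ and $P$. It consists of the elements of $Q$ which are holonomic over $k$.
\item If $k'\supseteq k$ is a differential field and $k'Q$ has constants $\CC$, then $k'Q/k'$ is a Picard--Vessiot extension with group $\Gal(Q/Q\cap k')$. In particular, $Q$ and $k'$ are algebraically independent over $Q\cap k'$.
\item There is an isomorphism $\bar k\otimes_kP\cong\bar k[G]$ under which $G$ acts by right translations and $D$ is the sum of the derivation of $\bar k$ and a right-invariant vector field.
\item The left translations descend to an action on $\Spec P$ of a $k$-form $\Gamma$ of $G$. Every $D$-stable $k$-subspace of $P$ is stable under $\Gamma$.
\end{enumerate}
\end{Pro}

The group $\Gamma$ is Katz's intrinsic Galois group \cite{Ka82}. We also use the following properties of algebraic groups; see \cite[18.2]{Bo}, \cite{KKLV}, \cite{Ro} and \cite{BS}.

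\begin{Pro}\label{groups}
A connected linear algebraic group in characteristic zero is unirational over its field of definition. Over an algebraically closed field, its Picard group is finite and its invertible regular functions are scalar multiples of characters. An invertible function on its product with an irreducible variety is a product of invertible functions on the factors. Its connected finite \'etale covers are isogenies of linear groups, and no new ones appear over a larger algebraically closed field.
\end{Pro}

Let $E=Q^H$ be an intermediate differential field, where $H\subseteq G$ is closed. Then $Y=(\Spec P)/H$ is a smooth $k$-variety with function field $E$, on which $\Gamma$ acts transitively. We call it the \emph{homogeneous model} of $E$. The map $\Spec P\to Y$ is smooth and surjective, so the local rings of $Y$ are the rings $E\cap P_\p$, and they are $D$-stable. By Proposition~\ref{pv}(1), if $\tau$ is a uniformizer at a prime divisor of $\Spec P$ or of $Y$, then
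\begin{equation}\label{unit}
D\tau\ \text{ is a unit at this divisor.}
\end{equation}
A \emph{semi-invariant} is a nonzero $s\in P$ with $\sigma s\in\CC^*s$ for all $\sigma\in H$. For such $s$, all $D^is/s$ lie in $E$.

\begin{Le}\label{semi}
The preimage in $\Spec P$ of a prime divisor of $Y$ is the zero set of a semi-invariant. Every element of $E^*$ is a quotient of two semi-invariants.
\end{Le}
\begin{proof}
The preimage is the zero set of some $s_0\in P$: this holds over $\bar k$ by Proposition~\ref{groups}, and we take a norm. Since $H^0$ fixes each component of the preimage, $(\sigma,y)\mapsto s_0(y\sigma)/s_0(y)$ is an invertible function on $H^0\times G$ over $\bar k$, equal to $1$ for $\sigma=1$. On $H^0\times G^0$ it is therefore a character of $H^0$. As $P$ embeds in $\bar k[G^0]$, the element $s_0$ is an eigenvector of $H^0$. The product of its images under representatives of $H/H^0$ is the required semi-invariant. Finally, since $P$ is normal, an element of $E^*$ lies in $P$ after multiplication by high powers of the semi-invariants attached to its poles.
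\end{proof}

\begin{Le}\label{unram}
Let $Q'/Q$ be a finite extension, unramified at every height one prime of $P$. Then every element of $Q'$ integral over $P$ is holonomic over $k$.
\end{Le}
\begin{proof}
By purity of the branch locus, the integral closure $P'$ of $P$ in $Q'$ is \'etale over $P$. Identify the components of $G$ with $G^0$ by constant right translations. By Proposition~\ref{groups}, $\bar k\otimes_kP'$ is a product of rings $\bar k[G']$, where $G'\to G^0$ is an isogeny over $\CC$. The unique extension of $D$ to $\bar k[G']$ is again the sum of the derivation of $\bar k$ and a right-invariant vector field. It thus preserves $\bar k\otimes W$ for each finite-dimensional $W\subset\CC[G']$ stable under left translations. These spaces exhaust $\bar k[G']$.
\end{proof}

\begin{Le}\label{coeff}
Let $k'$ be as in Proposition~\textup{\ref{pv}(2)}, and let $h$ be algebraic over $Q$ and holonomic over $k'$. Then the coefficients of the monic operator of least order over $k'$ annihilating $h$ are algebraic over $Q\cap k'$.
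\end{Le}
\begin{proof}
Let $\tilde E$ be the algebraic closure of $Q\cap k'$ in $k'$. The extension $k'/\tilde E$ is regular and algebraically independent from $Q\tilde E(h)$, so the two fields are linearly disjoint over $\tilde E$. The second contains all $D^ih$. Hence the first linear relation over $k'$ among the $D^ih$ is defined over $\tilde E$.
\end{proof}

\section{Preliminaries and auxiliary results}\label{sec3}

For $a\in\PP^1(\C)$ let $\nu_a$ be the order of vanishing at $a$, and put $|z|_a=\exp(-\nu_a(z))$. Extend $|\cdot|_a$ to $\overline{\C(x)}$. For a vector or a polynomial $p$ over $\C(x)$, let $|p|_a$ be the largest absolute value of a coefficient, and let $\HH(p)=\sum_a\log|p|_a$ be the projective height. For a single element put $\HH(z)=\HH(1,z)$, which is the degree of $z$. Heights extend to $\overline{\C(x)}$ with the usual normalization, under which the height of a polynomial in one variable is the sum of the heights of its roots.

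We use Siegel's lemma in the following form. If a nonzero subspace $V\subseteq\C(x)^n$ is cut out over $\overline{\C(x)}$ by linear forms whose heights add up to at most $M$, then $V$ contains a nonzero vector of height at most $M/\dim V$. Indeed, $V$ defines a subbundle of $\OO_{\PP^1}^n$ of degree at least $-M$, and this subbundle is a sum of line bundles.

Let $\theta\in\C(x)[[t]]$ be integral over $\C(x)[t]$. We call $\beta\in\overline{\C(x)}$ a \emph{branch point} of $\theta$ if the minimal polynomial of $\theta$ does not split in $\overline{\C(x)}[[t-\beta]]$. The next lemma says that if $\theta$ nearly converges on the unit disc at every place, then its branch points are nearly constant. Part (1) is of Dwork--Robba type \cite{DwR}. Part (2) uses Runge's method, in the spirit of Bombieri's treatment of Weil's decomposition theorem \cite{B83}.

\begin{Le}\label{runge}
Let $\Phi\in\C(x)[t,X]$ be monic in $X$ and of total degree at most $e$, with discriminant $\delta\in\C(x)[t]$ satisfying $\delta(0)\ne0$. Let $\theta\in\C(x)[[t]]$ be a root of $\Phi$, and let $\rho_a$ be the minimum of $1$ and the radius of convergence of $\theta$ for $|\cdot|_a$. Then the following hold.
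\begin{enumerate}
\item We have $\rho_a\ge|\delta(0)|_a/|\delta|_a$ for all $a$.
\item For every $j\ge1$ there is a constant $c=c(e,j)$ such that every branch point $\beta$ of $\theta$ satisfies
\[
\HH(\beta)\le\frac{e^2}{j}\HH(\Phi)+c\sum_a\log\frac1{\rho_a}.
\]
\end{enumerate}
\end{Le}
\begin{proof}
(1) Let $\partial=d/dt$. The derivation $\delta\partial$ preserves $\C(x)[t,\theta]$, and $\delta^{i+1}\partial^{i+1}=(\delta\partial-i\partial(\delta))\delta^i\partial^i$. Hence $\theta_i=\delta^i\partial^i\theta$ is integral over $\C(x)[t]$. Expand the roots of $\Phi$ as Puiseux series at $x=a$ with coefficients in $\overline{\C(t)}$. They have absolute value at most $|\Phi|_a$, and $\partial$ does not increase absolute values. So all conjugates of $\theta_i$ have absolute value at most $M=|\delta|_a^i|\Phi|_a$. Thus $\theta_i$ satisfies an equation $X^d+p_1X^{d-1}+\cdots+p_d=0$ with $p_l\in\C(x)[t]$ and $|p_l|_a\le M^l$. Setting $t=0$ gives $|\theta_i(0)|_a\le M$, which proves (1).

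(2) Let $d\le e$ be the degree of $\theta$ over $\C(x)(t)$, and let $\beta_1,\ldots,\beta_n$ be the conjugates of $\beta$. They are roots of $\delta$, so they are nonzero, $n\le2e^2$ and $\HH(\beta)\le2e\HH(\Phi)$. At each $\beta_i$ at most $d-2$ conjugates of $\theta$ are power series in $t-\beta_i$. The vector formed by $1$ and the first $j$ coefficients of such a series has height at most $c_1\HH(\Phi)$, where $c_1=c_1(e,j)\ge1$. This is because Newton's algorithm gives each coefficient as a root of a nonzero polynomial, whose coefficients are polynomials of bounded degree in $\beta_i$, the earlier coefficients and those of $\Phi$.

Put $m=\lceil c_1dnj\rceil$. We look for
\[
\psi=\sum_{u<m,\ l<d}p_{ul}\,t^u\theta^l,\qquad 0\ne p=(p_{ul})\in\C(x)^{dm},
\]
which vanishes to order at least $j$ whenever $\theta$ is replaced by one of these power series. This is a Galois-stable system of at most $(d-2)nj$ linear conditions, each of height at most $m\HH(\beta)+dc_1\HH(\Phi)$. The solution space has dimension at least $(d-1)m$. Siegel's lemma gives a solution with
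\begin{equation}\label{siegel}
\HH(p)\le\frac{d-2}{d-1}\,nj\,\HH(\beta)+\HH(\Phi).
\end{equation}
Write $\psi=bt^\mu+\cdots$ with $b\ne0$. The norm of $\psi$ is a nonzero polynomial in $t$ of bounded degree, divisible by $\psi$ in $\C(x)[[t]]$. So $\mu$ is bounded in terms of $e$ and $j$.

On the disc $|t|_a<\rho_a$ the series $\psi$ is bounded by $|p|_a|\Phi|_a^{d-1}$. If $\beta_i$ lies in this disc, then the expansion of $\theta$ about $\beta_i$ is one of the power series above, so $\psi$ has a zero of order at least $j$ there. The non-archimedean Schwarz lemma gives
\[
|b|_a\,\rho_a^{\mu+nj}\le|p|_a|\Phi|_a^{d-1}\prod_{i=1}^n\min(1,|\beta_i|_a)^j.
\]
Taking logarithms and using the sum formula, we find
\[
nj\,\HH(\beta)\le\HH(p)+(d-1)\HH(\Phi)+(\mu+nj)\sum_a\log\frac1{\rho_a}.
\]
Together with \eqref{siegel} this proves (2).
\end{proof}

The second lemma is used only for Theorem~\ref{thm1}.

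\begin{Le}\label{terms}
Let $\Lambda$ be an operator of order $q$ over $\C(u)$ with at most regular singularities at $0$ and $\infty$. Assume that its solutions continue holomorphically along every path in $\C^*$, and that its Wronskian has $w$ zeros in $\C^*$, counted with multiplicity. Then a Laurent polynomial solution has at most $w+q$ terms. If all exponents of $\Lambda$ at $0$ are real and at most $\lambda$, then such a solution has degree at most $w+\lambda$.
\end{Le}
\begin{proof}
If $\mathbf y$ is a basis of solutions with monodromy matrix $\exp(2\pi iM)$, then $\mathbf yu^{-M}$ is single-valued and of moderate growth on $\C^*$. So every solution is a finite sum $\sum_\alpha u^\alpha p_\alpha(\log u)$ with polynomials $p_\alpha$. In a generalized eigenspace of the monodromy all exponents $\alpha$ are congruent modulo $\mathbb Z$. This eigenspace is filtered by least exponent and by greatest exponent, and we choose a basis adapted to both filtrations.

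We obtain a basis $y_1,\ldots,y_q$ with least exponents $\lambda_i$ and greatest exponents $\lambda_i+w_i$, where $w_i\in\N$. The lowest terms of the $y_i$ are linearly independent, and so are the highest terms. The Wronskian with respect to $u\,d/du$, which is a power of $u$ times a polynomial, therefore has least exponent $\sum\lambda_i$ and greatest exponent $\sum(\lambda_i+w_i)$. Hence $\sum w_i=w$. Every exponent occurring in a solution lies in one of the sets $\{\lambda_i,\ldots,\lambda_i+w_i\}$, and both claims follow.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec4}

Fix a non-principal ultrafilter on $\N$, and let $\CC$ and $F$ be the ultrapowers of $\C$ and $\C(x)$. Then $F$ is a differential field with algebraically closed field of constants $\CC$. Put $K=\CC(x)\subset F$. A sequence in $\C(x)$ has bounded complexity along the ultrafilter exactly when its class is holonomic over $K$. All Picard--Vessiot extensions below are taken inside one differential extension of $F$ with constants $\CC$, in which every linear equation over $F$ has a fundamental system.

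A set is \emph{internal} if it is an ultraproduct of sets. The orders $\nu_a$ for $a\in\PP^1(\CC)$, heights, and cardinalities of internal sets or sums over them are computed componentwise. They take values in the ultrapower of $\mathbb R$. Orders of operators, degrees of field extensions and numbers of generators remain ordinary integers. We write $M=O(N)$ if $M\le cN$ for some real $c$, and $M=o(N)$ if this holds for all real $c>0$. For infinitely large $N$ put
\[
k_N=\{z\in F:\HH(z)=o(N)\},\qquad k_N^+=\{z\in F:\HH(z)=O(N)\}.
\]
The field $K$ consists of the elements of finite height. Since $\HH(Dz)\le2\HH(z)$, and a root of a polynomial has height at most that of the polynomial, $K$, $k_N$ and $k_N^+$ are differential fields which are algebraically closed in $F$.

The theorem will follow by repeated use of the next statement.

\begin{Pro}\label{descent}
Let $h\in F$ be integral over a Picard--Vessiot ring over $k_N$. If $h$ is holonomic over $k_N^+$, then it is holonomic over $k_N$.
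\end{Pro}

We prepare the proof with three lemmas. Fix $N$ and write $k=k_N$, $k^+=k_N^+$. Let $P\subset Q$ be a Picard--Vessiot ring and field over $k$, let $E=Q\cap k^+$, and let $Y$ be the homogeneous model of $E$.

Call an internal set $A\subset\PP^1(\CC)$ \emph{small} if $|A|=o(N)$. For instance, the zeros and poles of an element of $k^*$ form a small set. Call an ultrafilter $\omega$ on $\PP^1(\CC)$ \emph{generic} if it contains no small set. Every internal set which is not small belongs to a generic ultrafilter. For generic $\omega$,
\[
\OO_\omega=\{z\in F:\nu_a(z)\ge0\text{ for $\omega$-almost all }a\}
\]
is a $D$-stable valuation ring of $F$ containing $k$.

\begin{Le}\label{mild}
Let $s$ be a semi-invariant and $z_i=D^is/s$. Then $\sum_{a\in A}\log^+|z_i|_a=o(N)$ for every $i$ and every small set $A$.
\end{Le}
\begin{proof}
As $s$ is holonomic, there is a relation $z_q+b_1z_{q-1}+\cdots+b_q=0$ with $b_j\in k$. We have $z_{i+1}=Dz_i+z_1z_i$. If $z_1$ has a pole of order $n\ge2$ at $a$, then $z_i$ has a pole of order exactly $in$, and the relation forces $n\le\max_j\log^+|b_j|_a$. Hence $\log^+|z_i|_a\le i(1+\sum_j\log^+|b_j|_a)$ for all $a$. Now sum over $A$.
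\end{proof}

Part (2) of the next lemma is our gcd estimate. Its proof uses an auxiliary function vanishing along trajectories, as is usual in transcendence theory. A count of the same kind is used for entire curves in \cite{EC}.

\begin{Le}\label{centre}
\begin{enumerate}
\item For generic $\omega$, the ring $\OO_\omega$ extends to a $D$-stable valuation ring $\hat\OO_\omega$ of $FQ$ containing $P$. In particular, $\OO_\omega$ has a centre on $Y$.
\item This centre has codimension at most one.
\item Every prime divisor of $Y$ is the centre of $\OO_\omega$ for some generic $\omega$.
\end{enumerate}
\end{Le}
\begin{proof}
(1) For $a=(a_i)\in\CC$ let $F_a$ be the ultraproduct of the fields $\C((x-a_i))$, and let $\mathbb F\supset F$ be the ultraproduct of the $F_a$ with respect to $\omega$. The power series give a $D$-stable valuation ring $\mathbb O$ of $\mathbb F$, which extends $\OO_\omega$ and contains the algebraically closed field of constants of $\mathbb F$. The equation defining $P$ is nonsingular at $\omega$-almost all $a$, so it has a fundamental matrix which is invertible over $\mathbb O$. Then so is every fundamental matrix over $\mathbb F$. By the uniqueness of Picard--Vessiot extensions there is a differential $F$-embedding of $FQ$ into $\mathbb F$, and it maps $P$ into $\mathbb O$. The centre on $Y$ is the image of the centre on $\Spec P$.

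(2) Let $R\subset\OO_\omega$ be the coordinate ring of an affine neighbourhood of the centre, let $\q\subset R$ be the corresponding prime, and let $n=\dim R$. The ring $R$ is $D$-stable. Suppose that $\dim R/\q\le n-2$. Fix generators of $R$ and of $\q$. The set $A$ of those $a\in\CC$ where the former are regular and the latter vanish belongs to $\omega$. So $|A|\ge\varepsilon N$ for some real $\varepsilon>0$.

Let $R_m$ be the $k$-span of the monomials of degree at most $m$ in the generators. There is a constant $c$ such that $DR_m\subseteq R_{m+c}$, and $\HH(z)\le cmN$ for $z\in R_m$, for all $m\ge1$. Fix an integer $\lambda>c/\varepsilon$. On $z\in R_m$ we impose successively the conditions $D^jz\in\q$ for $0\le j<\lambda m$. By Leibniz's rule each of them is $k$-linear on the space cut out by the earlier ones, and it has codimension $O(m^{n-2})$ there. Since $\dim R_m\gg m^n$, there is a solution $z\ne0$ when $m$ is large.

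Express these $D^jz$ through the generators of $\q$ and $R$. Only finitely many coefficients from $k$ occur. Hence $z$ vanishes to order at least $\lambda m$ at all points of $A$ outside a small set. This gives $\lambda m\varepsilon N\le cmN+o(N)$, a contradiction.

(3) Let $s$ be the semi-invariant attached to a prime divisor $\Delta$ by Lemma~\ref{semi}. Then $z=Ds/s$ is regular on $Y\setminus\Delta$, and by \eqref{unit} it has a pole along $\Delta$. So $z\notin k$, and by Lemma~\ref{mild} the set of poles of $z$ in $\PP^1(\CC)$ is not small. Choose a generic $\omega$ containing this set. Then $z\notin\OO_\omega$, so the centre lies on $\Delta$. By (2) it equals $\Delta$.
\end{proof}

\begin{Le}\label{finite}
Every finite extension $E'\subset k^+$ of $E$ is contained in a Picard--Vessiot extension of $k$.
\end{Le}
\begin{proof}
Let $\pi\colon Y'\to Y$ be the normalization of $Y$ in $E'$. If $\pi$ is unramified in codimension one, then Lemma~\ref{unram} applies to $QE'/Q$. So $QE'$ is generated by finitely many elements holonomic over $k$, and we are done. Assume therefore that a prime divisor $\Delta'\subset Y'$ is ramified over $\Delta=\pi(\Delta')$.

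As $\Gamma$ acts transitively, some vector field from its Lie algebra is not tangent to $\Delta$. As $\Gamma^0$ is unirational, there is a rational curve $\gamma\in\Gamma(k(t))$ with $\gamma(0)=1$ which has this tangent vector at $t=0$. The rational map $(t,y)\mapsto\gamma(t)y$ defines a $k$-embedding $z\mapsto z^\gamma$ of $E$ into $E(t)\cap E[[t]]$, with $z^\gamma(0)=z$. By Hensel's lemma it extends uniquely to an embedding $E'\to E'[[t]]$ with the same property. We shall apply Lemma~\ref{runge} to a generator of its image.

\smallskip
\emph{Step 1: construction of $\theta$.} Let $\mathcal M$ be the set of $p\in E[t]$ such that $p(0)=1$ and $\sum_{a\in A}\log|p|_a=o(N)$ for all small $A$. By Gauss's lemma, $\mathcal M$ is closed under products and under passing to divisors with constant term $1$. For a semi-invariant $s$, Proposition~\ref{pv}(4) shows that $s^\gamma/s$ is a linear combination of the $D^is/s$, with coefficients in $k(t)$ regular at $0$. By Lemmas~\ref{semi} and~\ref{mild}, $z^\gamma/z$ is thus a quotient of elements of $\mathcal M$ for every $z\in E^*$.

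Write $E'=E(\eta)$, and let $X^d+u_1X^{d-1}+\cdots+u_d$ be the minimal polynomial of $\eta$, with discriminant $\delta_0$. Choose $b\in\mathcal M$ with all $bu_i^\gamma\in E[t]$. Then $\theta=b\eta^\gamma$ is a root of
\[
\Phi=X^d+bu_1^\gamma X^{d-1}+\cdots+b^du_d^\gamma\in E[t,X].
\]
The discriminant of $\Phi$ is $\delta=b^{d(d-1)}\delta_0^\gamma$. Hence $\delta/\delta(0)\in\mathcal M$. Also $\HH(\Phi)=O(N)$.

The series $\theta$ is determined by the finitely many coefficients of $\Phi$ and the simple root $\eta$ of $\Phi(0,X)$. It is therefore represented by a sequence of algebraic series over $\C(x)$, and we define $\rho_a$ componentwise. The same applies to $z^\gamma$ for any $z\in E'$. A polynomial identity among such series holds for almost all components, because a nonzero root of an equation of bounded degree in $t$ and $X$ vanishes to bounded order at $t=0$.

\smallskip
\emph{Step 2: the branch points of $\theta$ are algebraic over $k$.} Let $\omega$ be generic, and put $\OO=\OO_\omega\cap E$ and $\OO'=\OO_\omega\cap E'$. By Lemma~\ref{centre}, $\OO$ is either $E$ or the local ring of a prime divisor of $Y$. In the second case a uniformizer $\tau$ of $\OO$ is also one of $\OO'$. Otherwise $D\tau$ would lie in the maximal ideal of the $D$-stable ring $\OO'$, contrary to \eqref{unit}. So in both cases $\OO'/\OO$ is unramified. Hence $E'=E(\eta_1)$ for some $\eta_1\in\OO'$ whose minimal polynomial $\Psi$ lies in $\OO[X]$ and is such that $\Psi'(\eta_1)$ is a unit of $\OO'$.

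The map $(t,y)\mapsto\gamma(t)y$ is regular along $t=0$. So for each coefficient $z$ of $\Psi$ we have $z^\gamma=p_1/p_2$ with $p_1,p_2\in\OO[t]$ and $p_2(0)=1$. For $\omega$-almost all $a$, these polynomials and $\eta_1$ are integral at $a$ and $\Psi'(\eta_1)$ is a unit at $a$. For such $a$, Hensel's lemma, applied componentwise, shows that $\eta_1^\gamma$ has integral coefficients and converges on the open unit disc. Then $\theta\in E(t,\eta_1^\gamma)$ is meromorphic on this disc. Being a root of the monic polynomial $\Phi$, it is holomorphic there, and $\rho_a=1$.

Since $\omega$ was arbitrary, the internal set $\{a:\rho_a<1\}$ is small. Lemma~\ref{runge}(1) and $\delta/\delta(0)\in\mathcal M$ now give $\sum_a\log(1/\rho_a)=o(N)$.

Let $\beta$ be a branch point of $\theta$ over $E'(t)$. The minimal polynomial of $\theta$ over $E'(t)$ is absolutely irreducible, since it has the smooth rational point $(0,\eta)$. Absolute irreducibility and ramification over $\beta$ are constructible conditions on the coefficients, so $\beta$ is also a branch point componentwise. Lemma~\ref{runge}(2), used for every $j$, yields $\HH(\beta)=o(N)$. Thus $\beta$ is algebraic over $k$.

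\smallskip
\emph{Step 3: some branch point is not algebraic over $k$.} We work over $\bar k$, where $Y'$ stays irreducible because $k$ is algebraically closed in $F$. Let $U\subseteq\mathbb A^1$ be the domain of $\gamma$, put $\mu(t,y_1)=\gamma(t)\pi(y_1)$, and let
\[
\Xi=\{(t,y_1,y_2)\in U\times Y'\times Y':\mu(t,y_1)=\pi(y_2)\}.
\]
Take a general point $y$ of $\Delta'$. The image of $d\pi$ at $y$ is the tangent space of $\Delta$, and $\gamma'(0)$ is transversal to it. So $\mu$ is smooth at $(0,y)$, and $\Xi$ is smooth at $(0,y,y)$. The only component $\Xi_0$ through this point must contain the diagonal $\{(0,y_1,y_1)\}$. Its function field is therefore $\bar kE'(t,\theta)$.

Near $(0,y,y)$ the projection $\Xi_0\to U\times Y'$ is a smooth base change of $\pi$. So it is ramified over the component $W$ of $\mu^{-1}(\Delta)$ through $(0,y)$. At this point $W$ is smooth and transversal to the $t$-direction. Hence $W$ dominates $Y'$, and the function $t$ on $W$ is a branch point of $\theta$. If it were constant, we would have $W=\{0\}\times Y'$, which $\mu$ does not map into $\Delta$. This contradicts Step 2.
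\end{proof}

\begin{proof}[Proof of Proposition~\ref{descent}]
Let $h$ be integral over $P$, and let $L_h$ be the monic operator of least order over $k^+$ annihilating $h$. By Lemmas~\ref{coeff} and~\ref{finite} we may enlarge $Q$ so that the coefficients of $L_h$ lie in $E=Q\cap k^+$.

We first show that all solutions of $L_h$ are integral over $P$ and lie in $FQ$. Let $\tilde Q$ be the Picard--Vessiot extension of $k^+$ generated by $Q$ and these solutions, and let $\tilde G$ be its group. By minimality of $L_h$, the solution space is spanned by the $\sigma h$ with $\sigma\in\tilde G$. They are integral over $P$, since $\tilde G$ preserves $P$. Hence $\Gal(\tilde Q/k^+Q)$ is a finite normal subgroup of $\tilde G$, and so it commutes with $\tilde G^0$. As $k^+$ is algebraically closed in $F$, the stabilizer of $h$ meets every component of $\tilde G$. So the $\sigma h$ with $\sigma\in\tilde G^0$ already span the solution space. An element of $\Gal(\tilde Q/k^+Q)$ which fixes $h$ thus fixes all solutions. By the Galois correspondence, $\tilde Q=k^+Q(h)\subseteq FQ$.

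By Lemma~\ref{unram} it remains to prove that $Q(h)/Q$ is unramified at each height one prime $\p$ of $P$. The image $y\in Y$ of $\p$ has codimension at most one. If it has codimension one, choose by Lemma~\ref{centre} a generic $\omega$ with centre $y$. Let $\kappa$ be an algebraically closed field containing the residue field of $\p$ and, in this case, that of $\hat\OO_\omega$, both as extensions of the residue field of $y$. The Taylor map
\[
z\longmapsto\sum_{j\ge0}\overline{D^jz}\;\frac{\xi^j}{j!},
\]
where the bar denotes the residue class, gives differential homomorphisms from $P_\p$ and from $\hat\OO_\omega$ to $\kappa[[\xi]]$. They agree on $\OO_{Y,y}$. By Proposition~\ref{pv}(1) they are injective on $P$, and hence kill no nonzero element algebraic over $Q$. The first gives an embedding $\iota\colon Q\to\kappa((\xi))$, which by \eqref{unit} induces the normalized valuation at $\p$.

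The operator $\iota(L_h)$ has a fundamental system in $\kappa[[\xi]]$. If $y$ is the generic point of $Y$, this holds because it is monic with coefficients in $\kappa[[\xi]]$. Otherwise $L_h$ has a fundamental system in $\hat\OO_\omega$, as shown above, and the Taylor map does not kill its Wronskian.

Every extension of the valuation at $\p$ to $Q(h)$ is induced by an extension of $\iota$ to an embedding of $Q(h)$ into the field of Puiseux series over $\kappa$. Such an embedding respects the derivations. It maps $h$ to a solution of $\iota(L_h)$, and so into $\kappa[[\xi]]$. The ramification index is therefore $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Suppose that the theorem fails for some $d$ and $\ell$. A sequence of counterexamples with $\cx(h)\to\infty$ gives an element $h\in F$ which is integral over a Picard--Vessiot ring $P_0$ over $K$, but is not holonomic over $K$. Let $Q_0$ be the field of fractions of $P_0$.

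Elements of $F\setminus K$ whose heights have distinct orders of magnitude are algebraically independent over $K$, since each $k_N$ is algebraically closed in $F$. So the heights of the elements of $(Q_0\cap F)\setminus K$ have only finitely many orders of magnitude. Represent them by $N_1,\ldots,N_p$ with $N_j=o(N_{j+1})$. Put
\[
k_j=k_{N_j},\quad k_j^+=k_{N_j}^+\quad(1\le j\le p),\qquad k_{p+1}=F,\quad k_0^+=K.
\]
Then $Q_0\cap k_{j+1}\subseteq k_j^+$ for $0\le j\le p$.

Trivially $h$ is holonomic over $k_{p+1}$. If it is holonomic over $k_{j+1}$, then by Lemma~\ref{coeff} it is holonomic over $k_j^+$. If $j\ge1$, then by Proposition~\ref{descent} it is holonomic over $k_j$. By descending induction $h$ is holonomic over $k_0^+=K$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $f=g\circ h$ satisfy \eqref{ode}, put $m=\deg h$, and let $S$ be the set of roots of $a_r$. Write $\partial=d/dt$. For any germ $y=y(t)$, the chain rule gives $L(y\circ h)=\sum_{j\le r}b_j\cdot(\partial^jy)\circ h$. Here $b_j\in\C[x]$, $\deg b_j\le\ell+j(m-1)\le\ell m$ and $b_r=a_rh'^r$. Expanding the $b_j$ in the basis $1,x,\ldots,x^{m-1}$ of $\C[x]$ over $\C[h]$, we get
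\begin{equation}\label{split}
L(y\circ h)=\sum_{i=0}^{m-1}x^i\,(L_iy)\circ h,
\end{equation}
where the $L_i\in\C[t][\partial]$ have order at most $r$ and coefficients of degree at most $\ell$. Some $L_{i_0}$ has order exactly $r$. From $Lf=0$ we get $L_ig=0$ for all $i$, and hence $\cx(g)\le\ell$.

We next establish the list i)--iv), and assume $m>3\ell^2$. Let $\Lambda$ be the monic generator of the left ideal generated by the $L_i$ in $\mathcal D=\C(t)[\partial]$, and let $q\le r$ be its order. Then $\Lambda g=0$. By \eqref{split},
\begin{equation}\label{pull}
\Lambda y=0\quad\text{implies}\quad L(y\circ h)=0.
\end{equation}

\emph{The operator $\Lambda$ has at most $2\ell^2$ finite singular points.} In the $r$-dimensional space $\mathcal D/\mathcal DL_{i_0}$, the span of the $\partial^jL_i$ with $j<J$ grows strictly with $J$ until it becomes stationary. So it is stationary from $J=r$ on. Thus $\Lambda$ differs from a $\C(t)$-linear combination of the $\partial^jL_i$ with $j<r$ by a left multiple of $L_{i_0}$ of order less than $2r$, and is itself such a combination. The coefficients of these $\partial^jL_i$ form a matrix with $2r$ columns and polynomial entries of degree at most $\ell$. As the monic element of least order in the row space, $\Lambda$ is a row of the reduced echelon form. By Cramer's rule its coefficients have a common denominator of degree at most $2r\ell$.

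\emph{The operator $\Lambda$ is Fuchsian.} Suppose that it is irregular at $c\in\PP^1(\C)$. Then it has a slope of at least $1/q$ there (see \cite[Chapter 3]{PS}). By \eqref{pull}, $L$ has a slope of at least $e/q$ at each point of $h^{-1}(c)$ with ramification index $e$. The slopes of $L$ are at most $\nu_a(a_r)$ at a finite point $a$, and at most $\ell+1$ at infinity. Summing over the fibre gives $m/q\le\ell+1$, contrary to $m>3\ell^2$.

\emph{The local monodromy of $\Lambda$.} For $c\in\C$ let $e_c$ be the greatest common divisor of the multiplicities of the roots of $h-c$ outside $S$. Put $e_c=\infty$ if there is no such root. At a point outside $S$, every nonzero solution of $L$ is holomorphic and vanishes to order at most $r-1$. So if $e_c<\infty$, then by \eqref{pull} every nonzero solution of $\Lambda$ near $c$ is
\begin{equation}\label{local}
\text{a power series in $(t-c)^{1/e_c}$, of order at most $r-1$ in this variable.}
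\end{equation}
The polynomial $h-c$ has at most $|S\cap h^{-1}(c)|+m/e_c$ distinct roots. Counting the roots of $h'$ gives $\sum_c(m-|h^{-1}(c)|)=m-1$. Since $m>6\ell$, it follows that
\[
\sum_{c\in\C}\Bigl(1-\frac1{e_c}\Bigr)\le\frac{m-1+\ell}{m}<\frac76 .
\]
So either at most one $e_c$ exceeds $1$, or exactly two do and both equal $2$. We pass to an equivalent pair for which the exceptional values are $0$, respectively $\pm2$.

In both cases we use the following remark. If the nonzero elements of a $q$-dimensional space of holomorphic germs vanish to order at most $r-1$, then its Wronskian vanishes to order at most $q(r-q)\le\ell^2/4$.

Suppose first that $e_c=1$ for all $c\ne0$. By \eqref{local}, Lemma~\ref{terms} applies to $\Lambda$. The Wronskian vanishes only at singular points, so $w\le\ell^4/2$. If $e_0=\infty$, then all roots of $h$ lie in $S$, and $g$ has at most $w+q\le\ell^4$ terms. This is iii). If $e_0<\infty$, then the exponents of $\Lambda$ at $0$ lie in $[0,r-1]$, and $\deg g\le w+r-1\le\ell^4$. This is ii).

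Suppose next that $e_{\pm2}=2$ and $e_c=1$ otherwise. Then the roots of $h^2-4$ of odd multiplicity lie in $S$. Substitute $t=u+1/u$ in $\Lambda$. By \eqref{local}, the nonzero solutions of the new operator are holomorphic and vanish to order at most $r-1$ at every point of $\C^*$, including $u=\pm1$. It has at most $4\ell^2+2$ singular points in $\C^*$. So Lemma~\ref{terms} applies with $w\le\ell^4+\ell^2/2$, and $g(u+1/u)$ has fewer than $2\ell^4$ terms. This Laurent polynomial is invariant under $u\mapsto1/u$, which gives iv).

It remains to bound $\cx(h)$. A linear change of $h$ preserves boundedness, so we may use the equivalent pair. In case i) the bound is clear. In cases iii) and iv) it follows from \eqref{pow} and \eqref{cheb} with $n=1$. Indeed, $h'/h$, respectively $v=h'^2/(h^2-4)$, vanishes at infinity and has at most $\ell$ poles, all simple. In case ii), $h$ is a root of $g(X)-f$. After division by a constant this polynomial is monic of degree at most $\ell^4$, and its coefficients have complexity bounded in terms of $\ell$. So Theorem~\ref{thm2} applies.

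The converse follows from \eqref{pow}, \eqref{cheb} and the closure properties recalled after \eqref{ode}.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec6}

\begin{proof}[Proof of Theorem~\ref{thm3}]
We use the notation $\CC$, $K$, $F$ of Section~\ref{sec4}. Take any sequence of indices tending to infinity. Its class $n\in\CC$ is transcendental over $\C$, so we may regard $\Omega$ as a subfield of $\CC$ and $L$ as an operator over $K$. Both hypotheses on $L$ are unaffected by this extension of algebraically closed constant fields. The class $f\in F$ of the corresponding $G_n$ is a nonzero solution of $L$.

Let $P$ be any Picard--Vessiot ring over $K$ containing the solutions of $L$. Its group is transitive on the nonzero solutions. So the map
\begin{equation}\label{orbit}
(f,Df,\ldots,D^{r-1}f)\colon\Spec P\longrightarrow\mathbb A^r\setminus\{0\}
\end{equation}
is smooth, being an orbit map over $\bar K$. In particular $f,\ldots,D^{r-1}f$ are algebraically independent over $K$, and $L$ is an operator of least order annihilating $f$. As $f\notin K$ and the indices were arbitrary, $\deg G_n\to\infty$.

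Suppose that all the chosen $G_n$ are decomposable. We may assume that the same case of Theorem~\ref{thm1} holds for all of them.

In case i) we have $h\in\CC[x]$ with $\deg h\ge2$. The pullback by $h$ of the operator $L_{i_0}$ in \eqref{split} is an operator of order $r$ over $K$ which annihilates $f$. It is therefore proportional to $L$, contrary to the hypothesis.

In case ii) we have $g\in\CC[x]$, and by \eqref{both} we may enlarge $P$ to contain $h$. Let $b\in\CC$ be a root of $g'$. Then $h-b$ divides both $f-g(b)$ and $Df$ in $P$. By the smoothness of \eqref{orbit} these two elements have no common zeros in codimension one, so $h-b$ is a unit of $P$. By Propositions~\ref{pv}(3) and~\ref{groups}, $Dh/(h-b)$ is algebraic over $K$. So $f$ and $Df$ are algebraic over $K(h)$, which contradicts their independence.

In cases iii) and iv), $f$ is a finite sum of solutions of equations \eqref{pow} or \eqref{cheb} over $K$. Their Galois groups have abelian identity components. Then so does the Galois group of $L$, a contradiction.

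Thus $G_n$ is indecomposable for all large $n$. The last argument, with $h$ linear, also shows that for large $n$ the polynomial $G_n$ is not a power or a Chebyshev polynomial up to linear changes on both sides.

Now let $G_m(x)=G_n(y)$ have infinitely many integer solutions. By \cite[Theorem 1.1]{BT00} we have $G_m=\varphi\circ p_1\circ\lambda_1$ and $G_n=\varphi\circ p_2\circ\lambda_2$, with $\lambda_1,\lambda_2$ linear and $(p_1,p_2)$ a standard pair. In a standard pair either both degrees are at most $6$, or one member is a power or a Chebyshev polynomial up to linear changes over $\C$. For large $m,n$ it follows that $\deg\varphi\ge2$. By indecomposability $p_1$ and $p_2$ are linear, so $\deg G_m=\deg G_n$.
\end{proof}

As an example, consider the Ap\'ery polynomials
\[
G_n(x)=\sum_{j=0}^n\binom nj^2\binom{n+j}j^2x^j={}_4F_3(-n,-n,n+1,n+1;1,1,1;x).
\]
For transcendental $n$ the hypergeometric operator is irreducible, with finite singular points $0$ and $1$. The local monodromy is a single unipotent Jordan block at $0$ and a transvection at $1$. So the Galois group contains $\mathrm{Sp}_4$, by \cite[Theorem 6.5]{BH}. Suppose that the operator is a pullback by $h$. Both local monodromies have infinite order, so the fibres of $h$ through $0$ and $1$ lie in $\{0,1\}$. No nontrivial powers of the two monodromies are conjugate, so $h(0)\neq h(1)$. Hence $h$ is totally ramified at $0$ and at $1$, and is linear. Theorem~\ref{thm3} therefore applies.

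\end{document}
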